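\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\gl}{\mathfrak{gl}}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
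\DeclareMathOperator{\supp}{supp}

\title{Analytic torsion of flat superconnections and families of $h$-cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a bundle of $h$-cobordisms on a closed simply connected manifold $M$, we define analytic torsion classes with coefficients in a flat superconnection. We prove a Cheeger--M\"uller type theorem that computes them from Waldhausen's algebraic $K$-theory of $M$. It follows that, in the concordance stable range, these classes and the classical higher torsion detect all rational homotopy groups of the space of $h$-cobordisms on $M$. The new classes account for the whole contribution of the free loop space, which flat vector bundles do not see. The main analytic step is a transgression formula with no local term in any dimension. As an application, the de Rham complex twisted by a closed $3$-form detects bundles of $h$-cobordisms whose classical higher torsion vanishes.
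\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed simply connected manifold of dimension $n\ge5$, and let $\cH(M)$ be its space of $h$-cobordisms. This space classifies smooth bundles $W\to B$ of $h$-cobordisms with $\partial_0W=B\times M$, and its loop space is the pseudoisotopy group of $M$. Let $V$ be a finite-dimensional real vector space graded in degrees $\ge1$, with tensor algebra $U$ and free graded Lie algebra $\fL\subset U$. Let $\partial$ be a square-zero derivation of $U$ of degree $-1$ with $\partial V\subset[\fL,\fL]$. A \emph{flat superconnection with coefficients in $U$} is an operator
\[
\A=d+\partial+a,\qquad a\in\bigoplus_{j\ge1}\Omega^{j+1}(M)\otimes\fL_j,\qquad \A^2=0,
\]
on $\Omega(M)\otimes U$. On each finite-dimensional differential graded quotient of $U$ it is a flat superconnection in the usual sense. One example is the twisted de Rham differential $d+z\mathsf H$, where $\mathsf H$ is a closed $3$-form and $U=\RR[z]$. The universal example is Chen's formal connection \cite{Ch}, for which $V_j=H_{j+1}(M;\RR)$.

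Mickler \cite{Mi} proved the Cheeger--M\"uller theorem for flat superconnections proposed in \cite{AS}. His proof reduces the Ray--Singer metric to that of an ordinary flat bundle, so on a single manifold the components of higher form degree contribute only through a spectral sequence. For families, the higher torsion invariants of \cite{BL,Ig2,DWW} have flat vector bundles as coefficients. On a simply connected manifold they amount to one class in each degree divisible by four. The rational homotopy of $\cH(M)$ is in general much larger, since it contains most of the $S^1$-equivariant homology of the free loop space of $M$ \cite{Bu,Gw}. We show that the higher components of superconnections detect exactly the missing part.

Let $C\subset U/[U,U]$ be the subcomplex of cyclic words of length at least two. In \S\ref{sec:form} we use a zeta-regularized determinant to attach to a bundle of $h$-cobordisms the \emph{analytic torsion classes}
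\[
\cT_k(W)\in H^k(B;\RR)\otimes H_k(C),\qquad k\ge1.
\]
Evaluation on spheres gives a homomorphism $\cT_k\colon\pi_k\cH(M)\to H_k(C)$. On the topological side, Waldhausen's $K$-theory $A(M)$ comes with a surjection $b\colon\pi_{k+1}A(M)\to\pi_k\cH^\infty(M)$ onto the homotopy of the stable $h$-cobordism space. In \S\ref{sec:top} we define a trace $c_k\colon\pi_{k+1}A(M)\to H_k(C)$, using only fibre homotopy types.

\begin{thmA}[Cheeger--M\"uller theorem for families of $h$-cobordisms]
Let $\A$ be a flat superconnection on $M$ with coefficients in $U$, and let $k\ge1$. If $x\in\pi_k\cH(M)$ and $y\in\pi_{k+1}A(M)$ have the same image in $\pi_k\cH^\infty(M)$, then
\[
\cT_k(x)=\pm\,c_k(y),
\]
with a sign that does not depend on $x$ and $y$.
\end{thmA}

For the universal superconnection this gives a complete rational invariant.

\begin{thmB}
Let $\A$ be Chen's connection, let $k\ge1$, and assume $n\ge\max(2k+7,3k+4)$. Then the sequence
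\[
0\longrightarrow\pi_k\cH(D^n)\otimes\RR\longrightarrow\pi_k\cH(M)\otimes\RR\xrightarrow{\ \cT_k\ }H_k(C)\longrightarrow0
\]
is exact, where the first map is induced by an embedding $D^n\subset M$.
\end{thmB}

The first term is $K_{k+1}(\ZZ)\otimes\RR$. It vanishes unless $4$ divides $k$, and then it is spanned by Hatcher's bundle, whose classical higher torsion is non-zero (\cite[Ch.~6]{Ig2}; see \cite[\S5]{Go} and \cite{PZZ} for the analytic torsion of Bismut and Lott). So in this range \emph{an element of $\pi_k\cH(M)$ has finite order if and only if its classical higher torsion and its class $\cT_k$ both vanish}. We do not determine the sign in Theorem~A, and we do not treat non-trivial fundamental groups.

\subsection*{Strategy of the proof of Theorem~A}
The theorem says that the following diagram commutes up to sign.
\[
\begin{tikzcd}[column sep=6em,row sep=3em]
\pi_{k+1}A(M)\arrow[r,"c_k"]\arrow[d,"b"'] & H_k(C)\\
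\pi_k\cH^\infty(M) & \pi_k\cH(M)\arrow[l,"\text{stabilization}"']\arrow[u,"\cT_k"']
\end{tikzcd}
\]
By a theorem of Waldhausen \cite{Wa}, a multiple of any family of $h$-cobordisms bounds once it is stabilized and enough trivial handles are attached. The bounding family is not acyclic, and its fibre homotopy type represents $y$. We extend the torsion form over this family and apply Stokes' theorem. Two facts are needed. The first is that attaching the handles does not change the torsion class, which we prove in \S\ref{sec:exc} by comparing Fredholm determinants. The second is a formula for the differential of the torsion form.

\subsection*{The transgression formula}
The torsion form $\cT\in\Omega(B)\otimes C$ is defined for any bundle of compact cobordisms with a map to $M$. Let $\Pi$ and $h$ be the harmonic projection and the Hodge propagator of the family (\S\ref{ssec:def}).

\begin{thmC}
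In every fibre dimension,
\[
(d+\partial)\,\cT=-\Str\bigl(\Pi\,a\,(1+ha)^{-1}\bigr)_C,
\]
where the subscript denotes the component in $C$.
\end{thmC}

A formula of this kind normally contains a heat coefficient. To remove it we use the Laplacian $[\A,\delta]$, where $\delta$ is the untwisted fibrewise codifferential, in place of the Laplacian $[\A,\A^*]$ of \cite{MW,Mi}. Each factor $a$ then lowers the order in a filtration of the kind introduced by Getzler \cite{Ge}. Only terms linear in $a$ survive, and these have no component in $C$.

As an application, let $\mathsf H$ be a closed $3$-form with a non-zero period on some map $S^3\to M$. In \S\ref{sec:ex} we show that the torsion of $d+z\mathsf H$ is non-zero in every even degree $\ge4$ of the stable range.

\subsection*{Relation to earlier work}
Higher analytic and topological torsion with coefficients in flat vector bundles are compared in \cite{Go,PZZ,PY}. Lott \cite{Lt} constructed noncommutative torsion forms associated with the fundamental group. The groups in Theorem~B were computed by homotopy theory in \cite{Wa,WJR,Bu,Gw}, and we use their dimensions. The class $c_k$ is a de Rham version of the Loday--Quillen--Tsygan trace that underlies this computation. Related topological constructions are the torsion volume forms of Naef and Safronov \cite{NSa} and the models of the fibrewise Hochschild transfer of Naef and Stoll \cite{NSt}. Expanded in powers of $a$, our torsion form is a family version of the one-loop effective action of $BF$ theory, and Theorem~C is of the type of the quantum master equation. See \cite{Mn,CM} for these ideas. To our knowledge, no analytic invariant was previously shown to detect the free loop space part of $\pi_*\cH(M)$.

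\section{Preliminaries}\label{sec:prel}

Cohomology has real coefficients. Commutators are graded, and we use the Koszul sign rule.

\subsection{Coefficients}
We give $\Omega^i\otimes U_j$ the degree $i-j$, so that $\A$ has degree one. Put $U_\natural=U/[U,U]$. Since $\partial V\subset[\fL,\fL]$, word length gives a splitting of complexes
\[
U_\natural=\RR\oplus V\oplus C,
\]
and the image of $\fL$ in $U_\natural$ is $V$. We write $D=d+\partial$ on $\Omega(B)\otimes U_\natural$. A $D$-closed element of $\Omega(B)\otimes C$ of degree $i$ defines classes in $H^{k+i}(B)\otimes H_k(C)$ for all $k$.

\emph{Chen's connection} is a flat superconnection for which $V_j=H_{j+1}(M;\RR)$ and the part of $a$ of word length one represents the identity of $H^{\ge2}(M)$. It exists on every closed simply connected manifold and has the following properties \cite{Ch,Hn}.
\begin{enumerate}
\item[(C1)] $(U,\partial)$ is a model for the chain algebra of the based loop space $\Omega M$.
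\item[(C2)] Let $U^\vee$ be the graded dual of $U$. For a map $\rho\colon E\to M$, the complex $(\Omega(E)\otimes U^\vee,d+\partial+\rho^*a)$ computes the cohomology of the homotopy fibre of $\rho$, naturally in $E$.
\end{enumerate}
The second statement is the Eilenberg--Moore theorem, with the bar construction of $\Omega(M)$ replaced by its model $U^\vee$.

\subsection{Bundles of cobordisms}\label{ssec:cob}
A \emph{cobordism bundle} is a smooth bundle $W\to B$ with compact base and fibre, whose vertical boundary is a disjoint union $\partial_0W\sqcup\partial_1W$, together with a map $\rho\colon W\to M$. We write $a$ for $\rho^*a$. We choose a collar of the vertical boundary, a vertical metric and a horizontal distribution that are products on the collar, and we deform $\rho$ so that it is constant along the collar lines. Any two such choices are joined by a path.

Glue four copies of $W$ to a bundle $\widehat W\to B$ with closed fibres, carrying commuting reflections $\sigma_0$ and $\sigma_1$ in $\partial_0W$ and $\partial_1W$. All the data extend smoothly and invariantly to $\widehat W$. Let $\cE^0$ be the space of forms on $\widehat W$ that are odd under $\sigma_0$ and even under $\sigma_1$. It computes the cohomology of $(W,\partial_0W)$, also on each fibre. We denote the bundle of fibrewise relative cohomology by $H$, and call $W$ \emph{acyclic} if $H=0$.

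The space $\cE=\cE^0\otimes U$ is a right module over $\cR=\Omega(B)\otimes U$, and $\A$ acts on it. Our $\cR$-linear operators are families of fibrewise operators with coefficients in $\Omega(B)\otimes U$, where $U$ acts from the left. An operator of fixed degree involves only finitely many words, because the degree of forms on $W$ is bounded. On trace class operators the fibrewise supertrace $\Str$ takes values in $\Omega(B)\otimes U_\natural$. It vanishes on commutators, and $\Str[\A,S]=D\Str S$.

\subsection{The space of $h$-cobordisms}
Let $J$ be an interval and $\cH^\infty(M)=\operatorname{colim}_\ell\cH(M\times J^\ell)$. The upper and lower stabilization maps agree up to sign on homotopy groups. We use four results, for $k\ge1$.
\begin{enumerate}
\item[(H1)] \cite{Ig1} The map $\pi_k\cH(M)\to\pi_k\cH^\infty(M)$ is bijective if $n\ge\max(2k+7,3k+4)$, and likewise for $D^n$.
\item[(H2)] \cite[Thm.~1]{Wa}, \cite{WJR} For $X=M\times J^\ell$, let $\cP^m_r(X)$ be Waldhausen's space of cobordisms on $X$ inside $X\times[0,1]$ that are obtained, up to $h$-cobordism, by attaching $r$ trivial $m$-handles. Let $\cB^m_r$ be the classifying space of the homotopy automorphisms of $M\vee\bigvee^rS^m$ under and over $M$. Attaching $r$ standard handles, and passing from a cobordism to its homotopy type under and over $M$, gives maps
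\[
\cH(X)\longrightarrow\cP^m_r(X)\longrightarrow\cB^m_r.
\]
The inclusion of the standard handlebody gives a null-homotopy of the composite. In the colimit over $\ell,m,r$ one obtains a homotopy fibre sequence $\cH^\infty(M)\to\cP\to\cB$, and it remains one when the plus construction is applied to $\cP$ and $\cB$. The space $\cB^+$ is a component of $A(M)$, with addition induced by the wedge sum over $M$. The connecting map $b\colon\pi_{k+1}A(M)\to\pi_k\cH^\infty(M)$ is natural and surjective, with kernel isomorphic to $\pi^s_{k+1}(M_+)$.
\item[(H3)] \cite{Bu,Gw} The group $\pi_{k+1}A(M)\otimes\RR$ is the direct sum of $\pi_{k+1}A(\mathrm{pt})\otimes\RR=K_{k+1}(\ZZ)\otimes\RR$ and a space isomorphic to the reduced cyclic homology $\overline{HC}_k$ of the real chain algebra of $\Omega M$.
\item[(H4)] Let $\ell$ be even and large compared with $k$. Let $s_\ell\colon\pi_k\cH(M)\to\pi_k\cH(M\times S^\ell)$ be $\ell$-fold stabilization followed by trivial extension along $J^\ell\subset S^\ell$. Then $[W\times S^\ell]=\pm2\,s_\ell[W]$. This is the product formula for pseudoisotopies \cite[App.~I]{Ha}, \cite{BuL}, combined with (H1).
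\end{enumerate}

\section{The torsion form}\label{sec:form}

\subsection{Definition}\label{ssec:def}
The horizontal distribution splits the exterior differential as $d=d^v+\nabla+\iota_T$, where $d^v$ is the vertical differential, $\nabla$ is the connection given by Lie derivatives, and $T$ is the curvature \cite[\S III]{BL}. Let $\delta$ be the fibrewise adjoint of $d^v$, extended $\cR$-linearly, and put $\Delta=[d^v,\delta]$. Let $\nabla^*=\nabla+\omega$ be the adjoint of $\nabla$ for the $L^2$ metric. From $[\nabla,d^v]=0$ we get $[\nabla^*,\delta]=0$. Put
\[
D^*=\nabla^*+\partial,\qquad Q=\A-D^*=d^v+\iota_T-\omega+a,\qquad P=[\A,\delta]=[Q,\delta].
\]
The operators $Q$ and $P$ are $\cR$-linear, and $P$ commutes with $\A$ and $\delta$. The difference $P-\Delta$ is a first-order operator with nilpotent coefficients. So $P$ is a generalized Laplacian with the same spectrum as $\Delta$, and its resolvent and heat operator are given by finite perturbation series \cite[Ch.~9]{BGV}. Let $\Pi_a$ be its spectral projection for the eigenvalue $0$. Complex powers of $P$ are defined to be zero on $\im\Pi_a$.

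Put $K=\im\delta\subset\cE$. It is preserved by $P$, $\Delta$ and $D^*$. Since $\Delta$ is invertible on $K$, so is
\[
p=P|_K=\delta Q|_K.
\]
Let $N$ be the vertical form degree, and put $\zeta(s)=\Str_K(p^{-s})$ for $\operatorname{Re}s\gg0$.

\begin{lemma}\label{lem:basic}
We have $\ker\delta=\im\Pi_a\oplus K$, $\ker P=\im\Pi_a$ and $[\A,p^{-1}\delta]=1-\Pi_a$. Moreover $\zeta(s)=-\Str(NP^{-s})$, so $\zeta$ extends meromorphically and is regular at $s=0$.
\end{lemma}

\begin{proof}
The projection $\Pi_a$ kills $K$ and commutes with $\A$ and $\delta$. Hence $\delta\Pi_a=0$ and $P\Pi_a=0$. If $\delta v=0$, then $(1-\Pi_a)v=\delta QP^{-1}v\in K$. Since $p^{-1}\delta=\delta P^{-1}$, we also have $[\A,p^{-1}\delta]=PP^{-1}=1-\Pi_a$.

Both $N$ and $P^{-s}$ preserve the filtration $K\subset\ker\delta\subset\cE$, and $P^{-s}$ vanishes on the middle quotient. The odd map $\delta$ identifies the top quotient with $K$ and lowers $N$ by one. Therefore
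\[
\Str(NP^{-s})=\Str_K(Np^{-s})-\Str_K\bigl((N+1)p^{-s}\bigr)=-\zeta(s).
\]
The last assertion follows from the small time expansion of $\Str(Ne^{-tP})$.
\end{proof}

\begin{definition}
The \emph{torsion form} is $\cT=-\zeta'(0)_C\in\Omega(B)\otimes C$. It has degree zero.
\end{definition}

We write $Q_0$ and $p_0$ for the operators with $a=0$, and $\A_0=d+\partial$. The \emph{harmonic projection} $\Pi$ is the projection $\Pi_a$ for $a=0$, and the \emph{Hodge propagator} is $h=p_0^{-1}\delta$. These operators do not involve $U$, and $[d,h]=1-\Pi$. Put $u=1+ha$, which is invertible because $ha$ is nilpotent. Flatness means $[\A_0,a]=-a^2$, so
\begin{equation}\label{eq:conj}
[\A_0,u]=ua-\Pi a,\qquad u\,\A\,u^{-1}=\A_0+\Pi au^{-1}.
\end{equation}
The derivation of \eqref{eq:conj} uses only flatness and the relation $[d,h]=1-\Pi$.

\subsection{The differential of the zeta function}

\begin{lemma}\label{lem:var}
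For $\operatorname{Re}s\gg0$ we have $D\zeta(s)=-\dfrac{s}{1-s}\Str(QP^{-s})$.
\end{lemma}

\begin{proof}
Put $\nu=\delta Q^2|_K$. Since $[\A,P]=0$, we have $[D^*,P]=-[Q,P]=\delta Q^2-Q^2\delta$. On $K$ this reads $[D^*,p]=\nu$, so
\begin{equation}\label{eq:dzeta}
D\zeta(s)=-s\Str_K(\nu p^{-s-1}).
\end{equation}
Let $g(\lambda)=\lambda^{-s-1}$. Writing $P^{-s}=(Q\delta+\delta Q)g(P)$ and using cyclicity gives
\[
\Str(QP^{-s})=\Str\bigl(\delta Q^2g(P)\bigr)+\Str\bigl(\delta Qg(P)Q\bigr).
\]
Both operators on the right have their range in $K$, so their supertraces can be taken on $K$. The first one is $\Str_K(\nu g(p))$. For $v\in K$ we have $PQv=Qpv+\nu v$, and hence
\[
(\lambda-P)^{-1}Qv=Q(\lambda-p)^{-1}v+(\lambda-p)^{-1}\nu(\lambda-p)^{-1}v.
\]
Integrate this against $g$ around the positive spectrum and apply $\delta Q$. On $K$ we obtain
\[
\delta Qg(P)Q=\nu g(p)+\frac{p}{2\pi\mathrm i}\oint g(\lambda)(\lambda-p)^{-1}\nu(\lambda-p)^{-1}\,d\lambda.
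\]
The supertrace of this operator is $\Str_K\bigl(\nu(g(p)+pg'(p))\bigr)$. Since $2g+\lambda g'=(1-s)g$, we conclude that $\Str(QP^{-s})=(1-s)\Str_K(\nu p^{-s-1})$. Now use \eqref{eq:dzeta}.
\end{proof}

\subsection{The local term}

\begin{lemma}\label{lem:local}
The constant term in the small time expansion of $\Str(Qe^{-tP})$ has no component in $C$.
\end{lemma}

\begin{proof}
First suppose that the fibre is closed, of dimension $f$. In fibre coordinates $x^1,\dots,x^f$, let $\iota_i$ be contraction with $\partial/\partial x^i$. Filter differential operators by giving $\partial/\partial x^i$ and $\iota_i$ the \emph{weight} one, and multiplication by forms the weight zero. Weights are subadditive under composition. The generators of weight one are derivations of the graded commutative algebra of forms. Hence the commutator of operators of weights $i$ and $j$ has weight at most $i+j-1$, provided one of them does not involve $U$.

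The operators $d^v$ and $\iota_T$ have weight one. So does $\omega$, which is the sum of a derivation of the vertical exterior algebra and a scalar term. The Levi-Civita covariant derivatives have weight one, so $\delta$ has weight two. Therefore $Q_0$ has weight at most one, $[Q_0,\delta]$ has weight at most two, and $[a,\delta]$ has weight at most one.

The constant term is the integral of the supertrace of the component of homogeneity $-f-2$ in the symbol of $Q(P-\lambda)^{-1}$, where $\xi$ has homogeneity one and $\lambda$ has homogeneity two \cite[\S1.7]{Gi}. Define the weight of a symbol as its homogeneity plus its order in the $\iota_i$. In the recursive construction of the parametrix, a factor $(|\xi|^2-\lambda)^{-1}$ has weight $-2$, and derivatives in $x$ or $\xi$ do not increase weights. So the symbol of $([Q_0,\delta]-\lambda)^{-1}$ has weight at most $-2$. Each insertion of $[a,\delta]$, with the resolvent that accompanies it, lowers the weight by at least one. Thus the terms of $Q(P-\lambda)^{-1}$ with $j$ factors $a$ have weight at most $-1-j$. This includes the terms in which one factor comes from $Q$.

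In homogeneity $-f-2$ these terms have order at most $f+1-j$ in the $\iota_i$. The supertrace on $\Lambda\RR^f$ vanishes on operators of order less than $f$, so the terms with $j\ge2$ do not contribute. The terms with $j\le1$ have coefficients in $\RR\oplus\fL$, which maps to $\RR\oplus V\subset U_\natural$. This proves the lemma for closed fibres.

In general, the supertrace on $\cE$ is a linear combination of the supertraces of $\sigma Qe^{-tP}$ on $\widehat W$, for $\sigma\in\{1,\sigma_0,\sigma_1,\sigma_0\sigma_1\}$. We have treated $\sigma=1$. The map $\sigma_0\sigma_1$ has no fixed points and contributes $O(t^\infty)$. For $\sigma=\sigma_i$, up to $O(t^\infty)$ we may compute on $Y\times\RR$, where $Y$ is the fixed hypersurface. There $P=P_Y+\Delta_\RR$ and $Q=Q_Y+d_\RR$. Since $\Str(\sigma d_\RR e^{-t\Delta_\RR})=0$ and $\Str(\sigma e^{-t\Delta_\RR})=1$, the result is $\Str(Q_Ye^{-tP_Y})$. The closed case applies to $Y$.
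\end{proof}

\subsection{Proof of Theorem~C}
The function $\Str(QP^{-s})$ is regular at $s=0$, and its value there is the constant term of Lemma~\ref{lem:local} minus $\Str(Q\Pi_a)$. Lemmas~\ref{lem:var} and~\ref{lem:local} therefore give
\[
D\cT=-\Str(Q\Pi_a)_C.
\]
By Lemma~\ref{lem:basic}, both $\im\Pi_a$ and $\im\Pi$ project isomorphically onto $\ker\delta/K$. If $v\in\ker\delta$, then $u^{-1}v\in v+K$. If $v\in\im\Pi$, then \eqref{eq:conj} shows that $\A u^{-1}v\in u^{-1}\im\Pi\subset\ker\delta$, and hence $Pu^{-1}v=0$. So $u^{-1}$ is the isomorphism $\im\Pi\to\im\Pi_a$ that induces the identity on $\ker\delta/K$. By \eqref{eq:conj} it carries $\A_0+\Pi au^{-1}$ to $\A$. It also carries $\Pi D^*$ to $\Pi_aD^*$, because both correspond to the operator induced by $D^*$ on $\ker\delta/K$. Subtracting,
\[
\Str(Q\Pi_a)=\Str(Q_0\Pi)+\Str(\Pi au^{-1}).
\]
The first term on the right does not involve $U$. \qed

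If $W$ is acyclic, then $\Pi=0$ and $\cT$ is closed. Its classes $\cT_k(W)\in H^k(B)\otimes H_k(C)$ are natural under pullback. Applying Theorem~C over $B\times[0,1]$ shows that they are independent of the choices in \S\ref{ssec:cob} and depend on $\rho$ only up to homotopy. For a bundle of $h$-cobordisms on $M$, or on a product $M\times Y$, we take for $\rho$ an extension of the projection $\partial_0W\to M$. It is unique up to homotopy. This defines $\cT_k$ as a cohomology class on $\cH(M)$ and on $\cH(M\times Y)$.

\begin{lemma}\label{lem:prod}
If $W$ is acyclic and $Y$ is a closed manifold, then $\cT_k(W\times Y)=\chi(Y)\,\cT_k(W)$.
\end{lemma}

\begin{proof}
For product data we have $P=P_W+\Delta_Y$ and $N=N_W+N_Y$. The filtration in the proof of Lemma~\ref{lem:basic} gives $\Str e^{-tP_W}=0$. Hence $\Str(Ne^{-tP})=\chi(Y)\Str(N_We^{-tP_W})$ by the McKean--Singer formula.
\end{proof}

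\section{Propagators and excision}\label{sec:exc}

A \emph{propagator} is an operator $h'=h+e$ on $\cE^0$, where $e$ is an $\Omega(B)$-linear smoothing operator of degree $-1$. Then $\Pi'=1-[d,h']$ is smoothing, and \eqref{eq:conj} holds for $\Pi'$ and $u'=1+h'a$. The operator $u^{-1}u'-1$ is smoothing and nilpotent, so we may put
\[
\cT(h')=\cT+\Str\log(u^{-1}u')_C.
\]
The function $\Str\log$ is additive on products of operators of this form.

\begin{lemma}\label{lem:fred}
$D\cT(h')=-\Str(\Pi'au'^{-1})_C$.
\end{lemma}

\begin{proof}
Put $g=u^{-1}u'$. The first identity in \eqref{eq:conj}, for $u$ and for $u'$, gives
\[
g^{-1}[\A_0,g]=(a-g^{-1}ag)+u'^{-1}\Pi ag-u'^{-1}\Pi'a.
\]
The first term is $g^{-1}[g-1,a]$. Its supertrace vanishes by cyclicity, since $g-1$ is smoothing. Thus $D\Str\log g=\Str(\Pi au^{-1})-\Str(\Pi'au'^{-1})$. Add Theorem~C.
\end{proof}

Now let $W$ and $W'$ be cobordism bundles over $B$ with a common open subset $O$ on which all their data agree. Assume that in both bundles $a$ is supported in a compact subset of $O$. Let $\psi\in C_c^\infty(O)$ be equal to $1$ near $\supp a$ and constant along the collar lines near the boundary. Let $h$ be the Hodge propagator of $W$.

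\begin{lemma}\label{lem:loc}
For every propagator $h'$ on $W'$, the kernel of $h'-h$ is smooth on $O\times_BO$, and
\[
\cT_{W'}(h')=\cT_W\bigl(h+\psi(h'-h)\psi\bigr).
\]
\end{lemma}

\begin{proof}
Suppose first that $h'$ is the Hodge propagator of $W'$. For $\varepsilon\in[0,1]$ put $P_\varepsilon=[Q_0+\varepsilon a,\delta]$. This operator commutes with $\delta$, and its restriction to $K$ is $p_\varepsilon=p_0(1+\varepsilon ha)$. The zeta function $\zeta_\varepsilon$ of $p_\varepsilon$ is regular at $0$, as in Lemma~\ref{lem:basic}, and $\partial_\varepsilon\zeta_\varepsilon(s)=-s\Str(p_\varepsilon^{-s-1}\delta a)$. Since $\zeta_0$ does not involve $U$, we obtain
\[
\cT_W=\int_0^1\operatorname*{f.p.}_{s=0}\Str\bigl(p_\varepsilon^{-s-1}\delta a\bigr)_C\,d\varepsilon,
\qquad
p_\varepsilon^{-s-1}\delta=\frac1{\Gamma(s+1)}\int_0^\infty t^se^{-tP_\varepsilon}\delta\,dt,
\]
where f.p.\ is the constant term of the Laurent expansion. The same holds on $W'$.

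On compact subsets of $O\times_BO$ the two heat kernels differ by $O(t^\infty)$ as $t\to0$, together with all derivatives. The operators $e^{-tP_\varepsilon}\delta$ decay exponentially as $t\to\infty$. So the difference of the two operators $p_\varepsilon^{-s-1}\delta$ has a smooth kernel on $O\times_BO$ that is holomorphic in $s$. At $s=0$ this difference is
\[
(1+\varepsilon h'a)^{-1}h'-(1+\varepsilon ha)^{-1}h.
\]
Taking $\varepsilon=0$ proves the first assertion. In general we get
\[
\cT_{W'}-\cT_W=\int_0^1\Str\Bigl(\bigl((1+\varepsilon h'a)^{-1}h'-(1+\varepsilon ha)^{-1}h\bigr)a\Bigr)_C\,d\varepsilon.
\]
This expression involves the kernel of $h'$ only near $\supp a\times_B\supp a$, so we may replace $h'$ by the propagator $h+\psi(h'-h)\psi$ on $W$. The integrand is then the $\varepsilon$-derivative of $\Str\log\bigl((1+\varepsilon ha)^{-1}(1+\varepsilon h'a)\bigr)_C$, and the formula follows.

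For another propagator on $W'$, the extra term in $\cT_{W'}(h')$ also involves the kernels only near $\supp a\times_B\supp a$. The formula follows from the additivity of $\Str\log$.
\end{proof}

\begin{proposition}[Excision]\label{prop:exc}
Assume in addition that $W$ is acyclic, and that $O\to B$ is a subbundle whose fibres satisfy $H^*(O_b,O_b\cap\partial_0W)=0$. Let $h'$ be a propagator on $W'$ such that the kernel of $\Pi'$ vanishes on $O\times_BO$. Then $\cT_{W'}(h')-\cT_W$ is $D$-exact.
\end{proposition}

\begin{proof}
On $O$ we have $[d,h'-h]=0$. Let $\widehat O\subset\widehat W$ be the preimage of $O$. Smooth kernels on $O$ are forms on $\widehat O\times_B\widehat O$, twisted by the orientation bundle of the second factor and equivariant for the reflections in each factor. The operator $[d,\cdot\,]$ becomes the exterior differential. This complex is acyclic by the K\"unneth theorem and the Leray spectral sequence, since the first factor contributes $H^*(O_b,O_b\cap\partial_0W)=0$. So $h'-h=[d,\kappa]$ on $O$ for a smooth kernel $\kappa$.

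The kernels of $\psi(h'-h)\psi$ and $[d,\psi\kappa\psi]$ agree near $\supp a\times_B\supp a$. By Lemma~\ref{lem:loc}, $\cT_{W'}(h')=\cT_W(h+[d,\psi\kappa\psi])$. On the pullback of $W$ to $B\times[0,1]$, with coordinate $\varepsilon$, consider the propagator $h+[d,\varepsilon\psi\kappa\psi]$. Its commutator with $d$ is $1$, so its torsion form is closed by Lemma~\ref{lem:fred}. The restrictions of this form to the two ends are therefore cohomologous.
\end{proof}

\section{The topological class}\label{sec:top}

In this section, forms on a space are Sullivan's forms with smooth coefficients on its singular complex. On manifolds they may be replaced by ordinary forms, as usual. Infinite sums over the degree in $U$ are allowed.

\subsection{Models}
Let $(E,E_0)\to B$ be a fibration of pairs with a map $\rho\colon E\to M$. Assume that the fibrewise relative cohomology is a local system $H$ of finite rank, concentrated in one degree $m$, and let $\nabla^H$ be its flat connection. A \emph{model} for $E$ consists of
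\begin{enumerate}
\item an element $\theta\in\Omega(B;\End H)\otimes U_{>0}$ of degree one with $(\nabla^H+\partial+\theta)^2=0$;
\item an $\cR$-linear map $\Phi\colon\Omega(B;H)\otimes U\to\Omega(E,E_0)\otimes U$ of degree zero with $\A\Phi=\Phi(\nabla^H+\partial+\theta)$, whose part $\tau$ of word length zero induces the identity of $H$ on the fibres.
\end{enumerate}
The form $\Str\theta$ is $D$-closed, because $\Str\theta^2=0$.

\begin{lemma}\label{lem:model}
Models exist, and a model over a subcomplex of $B$ extends to $B$.
\end{lemma}

\begin{proof}
By the Serre spectral sequence there is a unique Thom class in $H^m(E,E_0;H^*)$ that restricts to the identity on fibres. A form $\tau$ representing it induces a quasi-isomorphism $\Omega(B;\End H)\to\Omega(E,E_0;H^*)$. Suppose that the two equations hold modulo words of length $\ge w$, and put
\[
F=(\nabla^H+\partial+\theta)^2,\qquad G=\A\Phi-\Phi(\nabla^H+\partial+\theta).
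\]
Both $\partial$ and $a$ raise word length. So the identities $[\nabla^H+\partial+\theta,F]=0$ and $\A G+G(\nabla^H+\partial+\theta)=-\Phi F$ say that the length $w$ part of $(F,G)$ is a cocycle in the mapping cone of $\tau$, tensored with $V^{\otimes w}$. This cone is acyclic, so $\theta$ and $\Phi$ can be corrected in length $w$ to remove the error. The cone is also acyclic relative to a subcomplex of $B$, which gives the second assertion.
\end{proof}

Applying the lemma to $B\times[0,1]$ shows that the class of $(\Str\theta)_C$ does not depend on the model. Denote its components by
\[
c_k(E)\in H^{k+1}(B)\otimes H_k(C).
\]
Models pull back along maps of bases, and along maps of pairs over $B$ and $M$ that induce an isomorphism on $H$. So $c_k$ is a characteristic class of the fibre homotopy type over $M$.

If the fibration is trivialized over $B'\subset B$, choose a model that is pulled back from a point over $B'$. Then $\theta|_{B'}=0$, and we obtain a relative class in $H^{k+1}(B,B')\otimes H_k(C)$. It is well defined, because $\theta$ has form degree at least two and so vanishes over an interval.

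In particular $c_k$ is defined on $\cB^m_r$. Direct sums of models are models for wedge sums over $M$, so $c_k$ is additive. Multiplying $\Phi$ by the generator of $H^1(J,\partial J)$ gives a model for the fibrewise suspension, and this changes the sign of $\Str\theta$. Hence the classes $(-1)^mc_k$ are compatible with both stabilizations. They define a class on $\cB$, and so on $\cB^+$. Evaluating it on spheres gives
\[
c_k\colon\pi_{k+1}A(M)\longrightarrow H_k(C).
\]
By construction, $c_k$ is natural for maps of $M$ and pullback of $a$.

\subsection{Surjectivity}

\begin{proposition}\label{prop:onto}
For Chen's connection on a closed simply connected manifold $M$ of any dimension, $c_k\colon\pi_{k+1}A(M)\otimes\RR\to H_k(C)$ is surjective.
\end{proposition}

\begin{proof}
Fix $m$ and $r$ large compared with $k$, and let $B$ be the universal cover of $\cB^m_r$. Put $\mathfrak g=\gl_r(U_{>0})$. A model for the universal fibration over $B$ gives a Maurer--Cartan element $\theta\in\Omega(B)\otimes\mathfrak g$. Equivalently, it gives a map of commutative differential graded algebras
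\[
\Theta\colon C^*(\mathfrak g)\longrightarrow\Omega(B)
\]
from the Chevalley--Eilenberg algebra, which is a simply connected Sullivan algebra of finite type.

\emph{Step 1: $\Theta$ is injective on $H^{k+1}$.} The homotopy fibre of $M\vee\bigvee^rS^m\to M$ is $F=\bigvee^rS^m\wedge(\Omega M)_+$. For $1\le j<m-1$, the Freudenthal and Hurewicz theorems give
\[
\pi_{j+1}B\otimes\RR=(\pi_{m+j}F)^r\otimes\RR\cong H_{m+j}(F)^r=M_r(H_j(\Omega M)).
\]
We claim that the map $\pi_{j+1}B\otimes\RR\to H_j(\mathfrak g)=M_r(H_jU)$ induced by $\Theta$ is an isomorphism.

Let $E\to S^{j+1}$ be the fibration classified by $f\in\pi_{j+1}B$. In the proof of Lemma~\ref{lem:model} we may replace the forms on $S^{j+1}$ by the span of $1$ and a normalized volume form $\mathrm{vol}$. This gives a model with $\theta=\mathrm{vol}\otimes X$, and the image of $f$ is the class of the cycle $X\in M_r(U_j)$. We take the model over the base point to be independent of $f$.

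Tensor $\Phi$ with $U^\vee$ over $U$. The result is a quasi-isomorphism, by the word length filtration. By (C2), it identifies the action of $X$ on $H\otimes H(U^\vee)$ with the Wang differential of the fibration over $S^{j+1}$ whose total space is the homotopy fibre of $E\to M$ and whose fibre is $F$. The Wang differential $H^{m+j}(F)\to H^m(F)$ is the transpose of the Hurewicz image of $f$. This proves the claim. By the Whitehead theorem for Sullivan algebras \cite{FHT}, $\Theta$ is an isomorphism on cohomology in degree $k+1$.

\emph{Step 2: the trace classes are non-zero.} Let $\varphi\ne0$ be a linear form on $H_k(C)$. Represent it by a linear form on $C_k$ that kills boundaries, and extend it by zero to $U_\natural$. Then $\varphi\circ\tr$ is a cocycle of degree $k+1$ in $C^*(\mathfrak g)$, and $\Theta$ sends its class to $\pm\varphi(c_k)$.

The $GL_r$-invariants form a direct summand of the Chevalley--Eilenberg chain complex of $\mathfrak g$. For $r$ large, invariant theory identifies this summand, in the degrees we need, with the symmetric algebra on the shifted Connes complex $C^\lambda(U_{>0})$ \cite[\S10.2]{Lo}. The projection $C^\lambda(U_{>0})\to V\oplus C$ is a quasi-isomorphism. Indeed, filtering by word length reduces this to the vanishing of the higher reduced cyclic homology of a tensor algebra in characteristic zero \cite[\S3.1]{Lo}. Hence $\varphi\circ\tr$ is non-zero in cohomology. By Step~1, $\varphi(c_k)\ne0$ on $H_{k+1}(\cB^m_r)$, and so also on $H_{k+1}(\cB^+)$.

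\emph{Step 3.} Since $c_k$ is additive, it vanishes on Pontryagin products of classes of positive degree in $H_*(\cB^+)$. By the Milnor--Moore theorem, this algebra is generated by spherical classes. So $\varphi(c_k)$ is non-zero on $\pi_{k+1}A(M)$.
\end{proof}

\section{Proofs of Theorems A and B}\label{sec:proofs}

\subsection{Bounding families}
Let $B$ be a compact oriented manifold of dimension $k+1$. Let $W'\to B$ be a cobordism bundle with $\partial_0W'=B\times M'$, whose fibrewise relative cohomology $H$ is concentrated in degree $m$. Suppose that near $\partial B$ it is constructed as follows. There is a bundle $W$ of $h$-cobordisms on $M'$ containing a trivial box $D'\times[0,1]$, where $D'\subset M'$ is a closed disc, and $W'$ is obtained by attaching a fixed set of trivial $m$-handles to the top of the box. Assume that $a$ vanishes on the handles and near the box.

The union of $M'$, the box and the handles is a trivial subfamily, and its inclusion is a fibre homotopy equivalence near $\partial B$. So $c_k(W')$ is defined as a class relative to $\partial B$.

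\begin{proposition}\label{prop:stokes}
In $H_k(C)$ we have $\bigl\langle\cT_k(W),[\partial B]\bigr\rangle=\pm\bigl\langle c_k(W'),[B,\partial B]\bigr\rangle$.
\end{proposition}

\begin{proof}
Let $h_0$ and $\Pi$ be the Hodge propagator and the harmonic projection of $W'$. By Lemma~\ref{lem:basic}, $\im\Pi\cong\Omega(B;H)$. Since $H$ is concentrated in one degree, $d$ acts on it as the flat connection $\nabla^H$. So $\Pi=\tau_0q$ with $\Omega(B)$-linear chain maps $\tau_0\colon\Omega(B;H)\to\cE^0$ and $q\colon\cE^0\to\Omega(B;H)$, where $q$ has a smooth kernel.

Near $\partial B$, the Thom forms of the cocores of the handles define another such map $\tau_1$, whose image is supported in the handles. By the uniqueness of the Thom class, $\tau_1-\tau_0=[d,\mu]$ near $\partial B$ for some $\Omega(B)$-linear map $\mu$. Multiply $\mu$ by a cutoff function on $B$ that is equal to $1$ near $\partial B$, and put
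\[
\tau=\tau_0+[d,\mu],\qquad h'=h_0-\mu q,\qquad u'=1+h'a.
\]
Then $h'$ is a propagator with $\Pi'=\tau q$, and $\tau=\tau_1$ near $\partial B$. Also $q\tau=1$, since $q\tau$ is a section of $\End H$ that induces the identity on fibre cohomology. Define
\[
\Phi=u'^{-1}\tau,\qquad \theta=q\,a\,u'^{-1}\tau.
\]
Equation \eqref{eq:conj} gives $\A\Phi=\Phi(\nabla^H+\partial+\theta)$. As $\Phi$ is injective, $\theta$ is flat, so $(\theta,\Phi)$ is a model.

Near $\partial B$ we have $a\tau=0$, and hence $\theta=0$ and $\Phi=\tau_1$. This restricts to a constant model on the trivial subfamily. Therefore $(\Str\theta)_C$ represents the relative classes $c_k(W')$. By Lemma~\ref{lem:fred},
\[
D\cT_{W'}(h')=-(\Str\theta)_C.
\]
By Stokes' theorem, the degree $k$ part of $\cT_{W'}(h')$ integrates over $\partial B$ to $\pm\langle c_k(W'),[B,\partial B]\rangle$, modulo $\partial C_{k+1}$.

Over $\partial B$, let $O$ be the complement of the box in $W$. It is an open subset of both $W$ and $W'$ that contains $\supp a$, and we choose the geometric data on the two bundles to agree on $O$, after shrinking $O$ slightly. Its fibres are acyclic relative to $\partial_0W$ by the Mayer--Vietoris sequence. The kernel of $\Pi'=\tau_1q$ vanishes on $O\times_{\partial B}O$. By Proposition~\ref{prop:exc}, $\cT_{W'}(h')$ and $\cT_W$ are cohomologous over $\partial B$.
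\end{proof}

\subsection{Proof of Theorem~A}
Pulling $a$ back along a self-map of $M$ that is homotopic to the identity changes neither $\cT_k$ nor $c_k$. So we may assume that $a$ vanishes on a disc in $M$.

By (H2) we have $\pi_{k+1}A(M)=\pi_{k+1}(\cP^+,\cH^\infty(M))$. The plus construction does not change homology. So the Hurewicz map gives a class
\[
z\in H_{k+1}(\cP,\cH^\infty(M);\QQ)
\]
whose boundary is the Hurewicz image of the stabilization of $x$, and whose image in $H_{k+1}(\cB,\mathrm{pt};\QQ)$ is the Hurewicz image of $y$. The class $z$ and the first relation come from a finite stage $(\cP^m_r(X),\cH(X))$, where $X=M\times J^\ell$. We may take $\ell$ even and as large as (H4) requires.

By Thom's theorem, a non-zero multiple of $z$ is represented by a compact oriented manifold $(B,\partial B)$ mapping to this pair. After multiplying $x$ and $y$ by an integer, we may assume that it represents $z$. This gives a smooth family of cobordisms on $X$. Extend it trivially to a family $W'$ on $M'=M\times S^\ell$, and let $\rho$ be the projection to $M$. After an isotopy, the standard handles lie over the disc on which $a$ vanishes.

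Proposition~\ref{prop:stokes} now applies. Its trivialization over $\partial B$ is the null-homotopy in (H2), so its right side is $\pm c_k(y)$. Its left side is $\pm\cT_k(s_\ell x)$. By (H4) and Lemma~\ref{lem:prod},
\[
2\,\cT_k(s_\ell x)=\pm\cT_k(x\times S^\ell)=\pm2\,\cT_k(x).
\]
Hence $\cT_k(x)=\pm c_k(y)$.

The pairs $(x,y)$ in the theorem form a group. We have shown that it is the union of the kernels of $\cT_k-c_k$ and $\cT_k+c_k$. A group is not the union of two proper subgroups, so the sign is constant. \qed

\subsection{Proof of Theorem~B}
By (H1) we may replace $\cH$ by $\cH^\infty$. Then Theorem~A and Proposition~\ref{prop:onto} show that $\cT_k$ is surjective.

The space $\cH^\infty(\mathrm{pt})$ is a retract of $\cH^\infty(M)$, so the first map is injective. By (H2) and (H3) its source has the dimension of $K_{k+1}(\ZZ)\otimes\RR$. An element in its image comes from a class $y\in\pi_{k+1}A(\mathrm{pt})$. The pullback of $a$ to a point is zero, so $c_k(y)=0$. By Theorem~A, the composite of the two maps is zero.

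It remains to count dimensions. By (C1) and Step~2 of the proof of Proposition~\ref{prop:onto}, the reduced cyclic homology in (H3) is
\[
\overline{HC}_k(U)=V_k\oplus H_k(C)=H_{k+1}(M)\oplus H_k(C).
\]
The kernel of $b\otimes\RR$ has the dimension of $H_{k+1}(M)$, by (H2). Therefore
\[
\dim\pi_k\cH(M)\otimes\RR=\dim K_{k+1}(\ZZ)\otimes\RR+\dim H_k(C),
\]
and the sequence is exact. \qed

\section{Examples}\label{sec:ex}

\subsection{The twisted de Rham complex}
Let $\mathsf H$ be a closed $3$-form on $M$. Take $U=\RR[z]$ with $z$ of degree two, $\partial=0$ and $a=z\mathsf H$. Setting $z=1$ in $\A$ gives the twisted differential $d+\mathsf H$. The complex $C$ has the basis $z^j$, $j\ge2$, so a bundle of $h$-cobordisms has twisted torsion classes
\[
\cT_{2j}(W,\mathsf H)\in H^{2j}(B;\RR),\qquad j\ge2.
\]

\begin{corollary}
Suppose that $\int_{S^3}f^*\mathsf H\ne0$ for some map $f\colon S^3\to M$. For every $j\ge2$ with $n\ge6j+4$, there is a bundle $W\to S^{2j}$ of $h$-cobordisms on $M$ with $\cT_{2j}(W,\mathsf H)\ne0$ and vanishing classical higher torsion.
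\end{corollary}

\begin{proof}
After rescaling $z$, the operator $d+zf^*\mathsf H$ is Chen's connection on $S^3$. By Proposition~\ref{prop:onto} there is a class $y'\in\pi_{2j+1}A(S^3)$ with $c_{2j}(y')\neq0$. By naturality, $c_{2j}(f_*y')\ne0$. By (H1), $b(f_*y')$ comes from some $x\in\pi_{2j}\cH(M)$, and Theorem~A gives $\cT_{2j}(x)\ne0$.

The classical higher torsion of $x$ vanishes if $j$ is odd. If $j$ is even, we may subtract from $x$ its component in the retract $\pi_{2j}\cH^\infty(\mathrm{pt})$. This does not change $\cT_{2j}(x)$, by Theorem~A. The Igusa--Klein torsion with trivial coefficients factors through the projection to this retract \cite{Ig2}, so it vanishes on the result.
\end{proof}

\subsection{Loops of pseudoisotopies}
For Chen's connection, $C_1=0$, and $C_2$ is spanned by the cyclic words $x_1x_2=-x_2x_1$ with $x_1,x_2\in V_1=H_2(M)$. The differential raises word length, and there are no words of degree two and length three. Hence $H_2(C)=\Lambda^2H_2(M;\RR)$. For $n\ge11$, Theorem~B gives an isomorphism
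\[
\cT_2\colon\pi_2\cH(M)\otimes\RR\xrightarrow{\ \cong\ }\Lambda^2H_2(M;\RR).
\]
So a loop of pseudoisotopies of $M$ has finite order if and only if the part of the torsion form that is quadratic in the closed $2$-forms of $M$ integrates to zero over the corresponding bundle on $S^2$.

\end{document}
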